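\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\hp}{\hat\psi}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\Tr}{Tr}

\title[Localization for non-Hermitian band matrices]{The localization transition for non-Hermitian random band matrices with non-Gaussian entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

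\begin{document}

\begin{abstract}
We study the eigenvectors of $N\times N$ non-Hermitian block band matrices of bandwidth $W$ with independent complex entries. The entry law may be any subgaussian law with a regular density and vanishing third moments. For every bandwidth, and for both open and periodic boundary conditions, we prove that all bulk eigenvectors decay exponentially on the scale $W^2$. For open boundary conditions we prove that they are completely delocalized once $W^2\geq N(\log N)^C$. This places the Anderson transition at $W=\sqrt N$, up to logarithmic factors, without assuming Gaussian entries or unitary invariance. We also prove that the least singular value of $X-z$ is at least $\exp(-(\log N)^C)$ at every bandwidth, where the earlier non-Gaussian bounds have the form $\exp(-N^{1+o(1)}/W)$. The main new ingredient replaces the Wegner estimate, which fails for the off-diagonal resolvent of a non-Hermitian matrix. It is derived from a positive mixture representation of the Kac--Rice density of a kernel vector.
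\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an $N\times N$ random matrix with independent centered entries, and let $\mu_X$ be the uniform probability measure on its eigenvalues. If the entries are i.i.d.\ with variance $1/N$, then $\mu_X$ converges to the circular law \cite{TV}, and for subgaussian entries all eigenvectors are spread evenly over the coordinates \cite{RV}. In a band matrix only the entries within distance of order $W$ from the diagonal are present. One asks which of these mean-field properties survive when $W\ll N$.

For the circular law the answer is now known. It was proved for $W\geq N^\gamma$, with $\gamma$ close to one, in \cite{JJLO,Tik}. Han \cite{Han24} reached $\gamma>5/6$ for Gaussian entries and $\gamma>8/9$ for subgaussian entries with a density, for all doubly stochastic variance profiles. The optimal condition $W\to\infty$ was obtained for periodic bands in \cite{Han26}, and for all doubly stochastic profiles by Han and Song \cite{HS}. So the global spectrum does not see the bandwidth.

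The eigenvectors are expected to see it. For Hermitian band matrices, Fyodorov and Mirlin \cite{FM} predicted a localization length of order $W^2$, and hence a transition at $W\approx\sqrt N$. Delocalization above this threshold was proved by Yau and Yin \cite{YY} for Gaussian blocks and by Erd\H os and Riabov \cite{ER} in general. Localization below it was proved by Drogin \cite{Dro} for block matrices whose entries have regular densities, after work of Schenker \cite{Sch}, Chen and Smart \cite{CS}, and Cipolloni, Peled, Schenker and Shapiro \cite{CPSS}.

The same transition is expected without symmetry of the matrix; see the introductions of \cite{Han26,SS}. The results in this direction that we know of concern Gaussian entries. The bound $\|\psi\|_\infty\leq W^{-1/10}N^{o(1)}$ for unit eigenvectors was shown in \cite{Han24}. M.~and T.~Shcherbina \cite{SS} found a crossover at $W\approx\sqrt N$ for correlations of characteristic polynomials. Very recently Han \cite{Han26b} obtained Poisson and Ginibre eigenvalue statistics for Gaussian block band matrices.

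In this paper we prove the transition of the eigenvectors for a general class of entry laws. The class is similar to the one for which the Hermitian problem was solved in \cite{Dro}. The point of our theorems is the non-Gaussian case, in which the blocks have no unitary invariance.

\subsection{Localization}

\begin{definition}[Entry law]\label{def:entry}
A complex random variable $\xi$ is \emph{admissible} if it is subgaussian,
\[
\E\xi=\E\xi^2=\E\xi^3=\E\,\xi|\xi|^2=0,\qquad \E|\xi|^2=1,
\]
and it has a positive $C^2$ density $f$ on $\C=\R^2$ such that the Hessian of $\log f$ is bounded.
\end{definition}

For example, one may take the uniform law on $\{\pm1\pm i\}$, add an arbitrarily small independent complex Gaussian, and normalize the variance. No condition is placed on the value of the fourth moment.

\begin{definition}[Block band model]\label{def:model}
Fix $\eps\in(0,1/3]$ and an admissible $\xi$. Let $N=LW$, and divide the indices into $L$ consecutive blocks of size $W$. The blocks form either a path (the \emph{open model}, $L\geq2$) or a cycle (the \emph{periodic model}, $L\geq3$), with graph distance $d$. Let $(s_{kl})$ be a symmetric stochastic $L\times L$ matrix with $s_{kl}\geq\eps$ if $d(k,l)\leq1$ and $s_{kl}=0$ otherwise. For $i$ in block $k$ and $j$ in block $l$, set
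\[
X_{ij}=\sqrt{s_{kl}/W}\,\xi_{ij},
\]
where the $N^2$ variables $\xi_{ij}$ are independent copies of $\xi$.
\end{definition}

The periodic model with $s_{kl}=1/3$ is the block band matrix of \cite{JJLO,Han24,Han26}. The letters $k,l,p,q$ used as subscripts refer to blocks, and $i,j,y$ refer to coordinates. Thus $\psi_k\in\C^W$ is a block of a vector and $X_{kl}$ is a $W\times W$ matrix. We write
\[
\varphi=\log N,\qquad \mathbb D_\eps=\{z\in\C:|z|^2\leq1-\eps\}.
\]
Constants $c,C>0$ depend only on $\eps$ and the law of $\xi$. An event holds \emph{with overwhelming probability} (w.o.p.) if, for every $K$, it fails with probability at most $N^{-K}$ when $N\geq N_0(K,\eps,\xi)$.

\begin{theorem}[Localization on the scale $W^2$]\label{thm:loc}
Let $X$ be the open or the periodic model, with any $W\geq1$. With overwhelming probability, every unit right eigenvector $\psi$ with eigenvalue in $\mathbb D_\eps$ has a center $k_*$ such that
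\[
\|\psi_k\|\leq\exp\Big(\varphi^C-c\,\frac{d(k,k_*)}{W}\Big)\qquad\text{for all }k.
\]
\end{theorem}

A distance of $W$ blocks is a distance of $W^2$ coordinates. So, after enlarging $C$, every bulk eigenvector has all but $e^{-\varphi^2}$ of its mass on $W^2\varphi^C$ consecutive coordinates. Since $X^T$ has the law of $X$, the same holds for left eigenvectors.

\subsection{Delocalization}

The next theorem shows that the scale $W^2$ is sharp.

\begin{theorem}[Complete delocalization]\label{thm:deloc}
There is $C_0$ such that the following holds for the open model with $W^2\geq N\varphi^{C_0}$. With overwhelming probability, every unit right eigenvector $\psi$ with eigenvalue in $\mathbb D_\eps$ satisfies
\[
\|\psi\|_\infty\leq\frac{\varphi^C}{\sqrt N},\qquad \max_k\big|L\|\psi_k\|^2-1\big|\leq\frac2\varphi .
\]
\end{theorem}

Hence the bulk eigenvectors of the open model occupy a vanishing fraction of the system for $W\leq\sqrt N\varphi^{-C}$, and are equidistributed for $W\geq\sqrt N\varphi^{C}$.

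\subsection{The resolvent and the least singular value}

The bandwidth restrictions in \cite{JJLO,Tik,Han24} come from least singular value bounds of the form $\exp(-N^{1+o(1)}/W)$. The lack of any better bound is discussed in \cite[Section 1]{Han26}, where a much stronger and possibly polynomial bound is predicted for balanced periodic bands. We prove a quasi-polynomial bound.

\begin{theorem}[Resolvent decay]\label{thm:res}
Let $X$ be the open or the periodic model, with any $W\geq1$. Uniformly in $z\in\mathbb D_\eps$, with overwhelming probability,
\[
\big\|\big((X-z)^{-1}\big)_{kl}\big\|\leq\exp\Big(\varphi^C-c\,\frac{d(k,l)}{W}\Big)\qquad\text{for all }k,l.
\]
In particular $s_{\min}(X-z)\geq\exp(-\varphi^{C})$ with overwhelming probability.
\end{theorem}

\begin{remark}[Scope]
We treat complex entries and variances that are constant on blocks. The paper does not cover real or discrete entries, nonzero third moments, the spectral edge, or local eigenvalue statistics. Theorem \ref{thm:deloc} is proved for the open model only.
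\end{remark}

\subsection{Main ideas and outline}

Write $G$ for the resolvent of an open chain of $n$ blocks. The Hermitian proofs combine a lower bound on the fluctuations of $\log\|G_{1n}\|$ with the Wegner estimate $\E\|G_{1n}\|^s\leq W^C$. Here the Wegner estimate cannot follow from regularity of the entries alone. Indeed, conjugation by $\operatorname{diag}(e^{\theta k}I_W)$ preserves regularity and changes $G_{1n}$ by an exponential factor. This is the imaginary gauge field of Hatano and Nelson \cite{HN}. Only the product $\|G_{1n}\|\|G_{n1}\|$ has an a priori bound. In Section \ref{sec:product} we adapt Drogin's argument to show that this product decays like $e^{-cn/W}$.

By the symmetry of $(s_{kl})$, the two factors have the same law, so $\log\|G_{1n}\|$ has a negative drift of order $n/W$. But resampling a single block can change it by an amount of order one. Martingale bounds therefore control its fluctuations only at the level $\sqrt n$, which the drift beats only after $W^2$ blocks. That would give the scale $W^3$. To reach $W^2$ we must show that $\|G_{1n}\|$ does not grow while $n\leq W\varphi^{-C}$.

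This is the content of Section \ref{sec:flat}, the main new part of the paper. We delete one row of $X-z$ and study the kernel vector $\psi$. The Kac--Rice formula gives the density of $g_k=\log(\|\psi_{k+1}\|^2/\|\psi_k\|^2)$ as an explicit factor $e^{-W\cH(g)}$ times a conditional second moment of a determinant. The first factor alone would make $\sum_kg_k$ of order $\sqrt{n/W}$. For non-Gaussian entries the second factor cannot be computed, and it can differ from its Gaussian value by a factor exponential in $n$. We show instead that it is a \emph{positive mixture} of terms whose logarithmic gradient is at most $\varphi^C$ per block. In each term all but about $\varphi^C$ rows per block are exactly Gaussian, and $g$ enters these rows through a matrix of bounded rank. A bounded gradient can move $\sum_kg_k$ only by $\varphi^Cn/W$.

The use of the Kac--Rice formula for non-Hermitian eigenvectors is due to Fyodorov \cite{Fyo}, who suggested applying it to Gaussian band matrices. Second moments of determinants were identified with mixed discriminants in \cite{Bar}, and are the main tool of \cite{HS}. Lemma \ref{lem:mixed}(a) is the elementary half of Gurvits' capacity bound \cite{Gur}.

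Section \ref{sec:tools} collects the tools, and Section \ref{sec:main} proves the three theorems.

\section{A list of auxiliary estimates}\label{sec:tools}

The Hessian bound gives $|\nabla\log f(x)|\leq C(1+|x|)$. It also gives $f(x+u)+f(x-u)\geq cf(x)$ for $|u|\leq1$. Integrating in $u$ and using the subgaussian tail, we obtain $f(x)\leq Ce^{-c|x|^2}$.

We use three known results. The first is due to Bobkov and Chistyakov \cite{BC}.
\begin{equation}\label{eq:BC}
\begin{minipage}{0.85\textwidth}
If independent complex variables $\zeta_j$ have planar densities bounded by $M$, and $\sum|b_j|^2=1$, then $\sum b_j\zeta_j$ has a density bounded by $eM$.
\end{minipage}
\end{equation}
The second is the standard large deviation bound \cite[Appendix B]{EYY}. Let $x,x'$ be independent vectors of at most $N$ copies of $\xi$, and let $A$ be deterministic. Then w.o.p.
\begin{equation}\label{eq:LDE}
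|x^*Ax-\Tr A|+|x^*Ax'|\leq\varphi^{C_1}\|A\|_{\rm HS},
\end{equation}
for a constant $C_1\geq1$. The third is that the inverse of a tridiagonal matrix $\mathsf Q$ with $c\leq\mathsf Q\leq C$ has entries decaying exponentially away from the diagonal \cite{DMS}.

\subsection{Diagonal blocks and spectral averaging}

Let $A$ be a square matrix of size at most $2W$ whose entries are independent multiples of $\xi$ with variances at least $c/W$. Let $A'$ be independent of $A$. If $s_{\min}(A+A')\leq1/t$, then some row lies within $\sqrt{2W}/t$ of the span of the others. By \eqref{eq:BC},
\begin{equation}\label{eq:apriori}
\Pp\big(\|(A+A')^{-1}\|>t\big)\leq CW^3t^{-2}.
\end{equation}
By the Schur complement formula, this applies to a resolvent restricted to one block or to two adjacent blocks. So for every block band matrix considered below, the matrices
\begin{equation}\label{eq:local}
G_{kk},\quad G_{k,k\pm1},\quad X_{kk},\quad X_{k,k\pm1},\quad X_{k,k\pm1}^{-1}
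\end{equation}
have norm at most $e^{\varphi^2}$ w.o.p. Moreover $\E\|G_{kk}\|\leq CW^2$.

The next lemma passes from a fixed $z$ to the eigenvalues.

\begin{lemma}\label{lem:average}
For each coordinate $y$ and each $z\in\mathbb D_\eps$, let $\mathcal E_y(z)$ be an event of probability at most $\theta$. Assume that it is jointly measurable in $(X,z)$ and does not depend on $X_{yy}$. Then, with probability at least $1-CN^3\theta$, for every eigenvalue $\lambda\in\mathbb D_\eps$ there is a $y$ such that $\mathcal E_y(\lambda)$ does not occur.
\end{lemma}

\begin{proof}
The spectrum is almost surely simple. Let $P^\lambda$ be the spectral projection of $\lambda$, so that $\partial\lambda/\partial X_{yy}=P^\lambda_{yy}$. Fix all entries except $X_{yy}$. The determinant is affine in $X_{yy}$, so an eigenvalue with $P^\lambda_{yy}\neq0$ determines $X_{yy}$. Change variables from $X_{yy}$ to $\lambda$. Since $X_{yy}$ has a density bounded by $CW$,
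\[
\E\sum_{\lambda\in\mathbb D_\eps}|P^\lambda_{yy}|^2\mathbf 1_{\mathcal E_y(\lambda)}\leq CW\int_{\mathbb D_\eps}\Pp(\mathcal E_y(z))\,d^2z\leq CW\theta.
\]
Sum over $y$, and note that $\Tr P^\lambda=1$ implies $\sum_y|P^\lambda_{yy}|^2\geq1/N$.
\end{proof}

\subsection{Mixed discriminants}

Let $H_1,\dots,H_p$ be positive semidefinite $m\times m$ matrices, with multiplicities $m_1+\dots+m_p=m$. Let $\cD$ be the coefficient of $\prod u_a^{m_a}$ in $\det(\sum u_aH_a)$. When all multiplicities equal one we write $D(H_1,\dots,H_m)$. In general $\cD\prod m_a!$ is the value of $D$ with $H_a$ repeated $m_a$ times. If a matrix $R$ has independent rows $R_i$, then the Cauchy--Binet formula gives
\begin{equation}\label{eq:second}
\E|\det R|^2=D(\E R_1^*R_1,\dots,\E R_m^*R_m).
\end{equation}
So $D$ is multilinear, nonnegative, and increasing in each argument.

\begin{lemma}\label{lem:mixed}
\begin{enumerate}
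\item[(a)] $\cD\leq\prod_a(\Tr H_a/m_a)^{m_a}$.
\item[(b)] Suppose that one argument $H_a$ varies, with $-\Lambda H_a\leq\dot H_a\leq\Lambda H_a$. Then $|\dot\cD|\leq\Lambda\min(m_a,\operatorname{rank}\dot H_a)\,\cD$.
\item[(c)] Suppose that $m'$ arguments of multiplicity one have the form $\mathsf C+\mu_i^*\mu_i$, with row vectors $\mu_i$ and a common $\mathsf C\geq0$. Then $\cD$ is unchanged if we replace them by the single argument $s\mathsf C+\sum_i\mu_i^*\mu_i$, of multiplicity $m'$, and integrate against $e^{-s}ds$ over $s>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
All coefficients of the polynomial are nonnegative, and $\det H\leq e^{\Tr H-m}$ for $H\geq0$. Taking $u_a=m_a/\Tr H_a$ gives (a).

For (b) and (c), represent the arguments by Gaussian rows as in \eqref{eq:second}. Let $R'$ consist of the $m'$ rows under consideration, and condition on the others. Then $|\det R|=|\det(R'V)|$, where the $m'$ columns of $V$ are a suitably scaled basis of the kernel of the other rows, or $V=0$. If the rows of $R'$ are centered with covariance $H$, then $\E|\det(R'V)|^2=m'!\det(V^*HV)$. So, as a function of $H_a$, the quantity $\cD$ is a positive mixture of the functions $\det(V^*H_aV)$. Each of these satisfies the bound in (b).

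For (c), let $\mathsf M$ be a square matrix of size $m'$ and let $Z$ have independent standard complex Gaussian entries. Expanding in minors gives
\[
\E|\det(\mathsf M+Z)|^2=\sum_j(m'-j)!\,e_j(\mathsf M^*\mathsf M)=\int_0^\infty e^{-s}\det(s+\mathsf M^*\mathsf M)\,ds,
\]
where $e_j$ is the $j$-th elementary symmetric function of the eigenvalues. After a linear change of variables, rows with means $\mu_i$ and covariance $\mathsf C$ therefore satisfy
\[
\E|\det(R'V)|^2=\int_0^\infty e^{-s}\det\Big(V^*\Big(s\mathsf C+\sum_i\mu_i^*\mu_i\Big)V\Big)ds.\qedhere
\]
\end{proof}

\subsection{A local limit theorem}

For a unit vector $b\in\C^m$, a vector $\omega\in\C^m$ and $\zeta,\omega_0\in\C$, set
\[
Q=\pi e^{|\zeta|^2}\,\E\Big[\big|\omega_0+\textstyle\sum_j\omega_j\xi_j\big|^2\,\delta\big(\sum_jb_j\xi_j-\zeta\big)\Big].
\]
Here $\E[F\delta(Z-\zeta)]$ is the density of $Z$ at $\zeta$ times $\E[F\mid Z=\zeta]$. Let $Q^G$ be the same quantity for standard complex Gaussian $\xi_j$.

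\begin{lemma}\label{lem:LCLT}
Let $\kappa$ be small, $\max_j|b_j|\leq\kappa$, $m\leq\kappa^{-3}$ and $|\zeta|\leq\kappa^{-1/4}$. Then
\[
|Q-Q^G|\leq C\kappa^2(1+|\zeta|)^C\big(|\omega_0|^2+\|\omega\|^2\big).
\]
If $b,\zeta,\omega$ depend smoothly on a parameter, with $|\dot b_j|\leq C|b_j|$ and $|\dot\zeta|\leq C|\zeta|$, then the derivative of $Q-Q^G$ obeys the same bound with $\|\omega\|^2+\|\dot\omega\|^2$ in place of $\|\omega\|^2$.
\end{lemma}

\begin{proof}
Identify $\C$ with $\R^2$, so that $b_j$ is $|b_j|$ times a rotation. The function $M(\theta)=\E e^{\theta\cdot\xi}$ is entire on $\C^2$. The moment assumptions give $\log M(\theta)=\theta\cdot\theta/4+O(|\theta|^4)$ near $0$. For real $\tau,s$ with $|\tau|\leq1$,
\begin{equation}\label{eq:char}
|M(\tau+is)|\leq M(\tau)(1+c|s|^2)^{-1/2}.
\end{equation}
This follows from Taylor expansion for small $s$, from integration by parts for large $s$, and from compactness in between.

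Put $F=|\omega_0+\sum\omega_j\xi_j|^2$, $\theta=2\zeta+is$ and $\theta_j=b_j^T\theta$. Fourier inversion gives
\[
Q=\frac{e^{|\zeta|^2}}{4\pi}\int_{\R^2}e^{-\theta\cdot\zeta}\,\E\big[Fe^{\sum_j\theta_j\cdot\xi_j}\big]\,ds,\qquad\text{and}\qquad e^{|\zeta|^2-\theta\cdot\zeta+\theta\cdot\theta/4}=e^{-|s|^2/4}.
\]

For $|s|\leq\kappa^{-1/4}$ the expectation in the integral equals
\[
\prod_jM(\theta_j)\Big[\big(\omega_0+\textstyle\sum\omega_j\alpha_j\big)\big(\bar\omega_0+\sum\bar\omega_j\alpha_j'\big)+\sum|\omega_j|^2\upsilon_j\Big].
\]
Here $\alpha_j,\alpha_j'$ are linear combinations of the first derivatives of $\log M$ at $\theta_j$, and $\upsilon_j$ is its Laplacian there. They differ from their Gaussian values by $O(|\theta_j|^3)$ and $O(|\theta_j|^2)$ respectively. The product equals $e^{\theta\cdot\theta/4}(1+O(\kappa^2|\theta|^4))$. Since $\sum|\omega_j||b_j|^3\leq\kappa^2\|\omega\|$, this region gives the stated error.

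For $|s|>\kappa^{-1/4}$, expand $F$ into $O(m^2)$ terms. In each term at most two factors $M(\theta_j)$ are replaced by bounded derivatives of $M$. By \eqref{eq:char} and concavity of the logarithm, the remaining factors times $e^{|\zeta|^2-\theta\cdot\zeta}$ are bounded in modulus by $C(1+c\kappa^2|s|^2)^{-1/(4\kappa^2)}$. So this region contributes $O(e^{-c\kappa^{-1/2}})(|\omega_0|^2+\|\omega\|^2)$, and the same holds for $Q^G$.

For the derivative, keep the contour fixed and differentiate under the integral. We have $|\dot\theta_j|\leq C|b_j||\theta|$, so the analytic error terms in the first region keep their order. In the second region at most one more factor is differentiated. In both regions we lose only powers of $1+|\theta|$.
\end{proof}

\section{Flatness of kernel vectors on short chains}\label{sec:flat}

We need a slightly more general model, with a shift that depends on the block.

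\begin{definition}
A \emph{balanced chain} of length $n$ is a matrix $X-\operatorname{diag}(z_kI_W)$, where $X$ is built as in the open model on $n$ blocks. We assume that $(s_{kl})$ is stochastic and tridiagonal, with entries at least $\eps^2$ on the three diagonals. In place of symmetry we assume that
\begin{equation}\label{eq:balance}
r_k:=|z_k|^2\leq1-\eps,\qquad(1-r_k)s_{kl}=(1-r_l)s_{lk}.
\end{equation}
\end{definition}

Fix a coordinate $y$, lying in block $k_0$. Let $Y$ be a balanced chain with row $y$ deleted. Every maximal minor of $Y$ is a nonzero polynomial in the entries. So almost surely $\ker Y$ is spanned by a vector $\psi$ with no zero coordinate. Set
\[
q_k=\|\psi_k\|^2,\qquad v_k=\sum_ls_{kl}q_l,\qquad t_i=\frac{Wr_k|\psi_i|^2}{v_k}\quad(i\text{ in block }k).
\]
In this section $N$ is any integer with $N\geq nW$, and $\varphi=\log N$.

\begin{proposition}\label{prop:flat}
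There are constants $a$ and $C_0$ such that the following holds whenever $2\leq n\leq W\varphi^{-C_0}$. With overwhelming probability, if $t_y\leq\varphi^3$, then
\begin{gather}
|\psi_j|^2\leq\varphi^av_k/W\qquad\text{for all $k$ and all $j$ in block $k$},\label{eq:inblock}\\
|\log(q_k/q_l)|\leq1/\varphi\qquad\text{for all }k,l.\label{eq:flat}
\end{gather}
\end{proposition}

All constants in this section are independent of $C_0$, which is chosen last. Note that $W\geq\varphi^{C_0}$.

\subsection{Delocalization inside a block}

We first prove \eqref{eq:inblock}. The argument uses the Schur complement technique of local laws, with a regularization supported on three blocks. It does not require solving a self-consistent equation.

\begin{proof}[Proof of \eqref{eq:inblock}]
Fix $k$, and let $\mathcal I$ be the set of coordinates in the blocks at distance at most one from $k$. Let $\Pi$ project onto the row and column indices in $\mathcal I$. For $\eta>0$ put
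\[
\mathsf K=\begin{pmatrix}0&Y\\-Y^*&0\end{pmatrix}+\eta\Pi,\qquad\mathsf G=\eta\,\Pi\mathsf K^{-1}\Pi,\qquad\nu=\Tr\mathsf G.
\]
The matrix $\mathsf K$ is invertible, because $Y$ has full row rank and $\psi_{\mathcal I}\neq0$. Let $\mathsf G^r$ and $\mathsf G^c$ be the diagonal blocks of $\mathsf G$ indexed by rows and by columns. They are Hermitian, since conjugating $\mathsf K$ by $\operatorname{diag}(I,-I)$ gives $\mathsf K^*$. We record four facts.
\begin{enumerate}
\item[(i)] From $\mathsf K+\mathsf K^*=2\eta\Pi$ we get $\mathsf G+\mathsf G^*=2\mathsf G\mathsf G^*$. Hence $\|\mathsf G\|\leq1$, $\|\mathsf G\|_{\rm HS}^2=\nu$, and $\mathsf G^r,\mathsf G^c\geq0$.
\item[(ii)] Take the trace of the row block of $\mathsf K^{-1}\mathsf K=I$ and of the column block of $\mathsf K\mathsf K^{-1}=I$. Subtracting gives $\Tr\mathsf G^c-\Tr\mathsf G^r=1$.
\item[(iii)] We have $\eta\partial_\eta\mathsf G=\mathsf G-\mathsf G^2$, so $\nu(2\eta)\leq4\nu(\eta)$.
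\item[(iv)] We have $\mathsf G^c\psi_{\mathcal I}=\psi_{\mathcal I}$, so $|\psi_j|^2\leq\mathsf G^c_{jj}\|\psi_{\mathcal I}\|^2\leq C\mathsf G^c_{jj}v_k$.
\end{enumerate}

For $j\neq y$ in block $k$, the Schur complement formula for row $j$ and column $j$ reads
\begin{equation}\label{eq:schur}
\mathsf G^c_{jj}=\frac{\eta(\eta+P_j)}{(\eta+P_j)(\eta+Q_j)+|z_k-X_{jj}+O_j|^2}.
\end{equation}
If $k=k_0$, then also $\mathsf G^c_{yy}=\eta/(\eta+Q_y)$. Here $P_j$ is a quadratic form in row $j$ of $X$, $Q_j$ is a quadratic form in column $j$, and $O_j$ is a bilinear form in both. Their coefficient matrices are blocks of $\eta^{-1}\mathsf G^{(j)}$, where $\mathsf G^{(j)}$ is defined like $\mathsf G$ after deleting row and column $j$. The matrix $\mathsf G^{(j)}$ satisfies (i) and differs from a submatrix of $\mathsf G$ by rank at most two. So their partial traces differ by $O(1)$.

Put $m=\nu/(W\eta)$ and $A=\varphi^{2C_1+4}$. By \eqref{eq:LDE} and (ii), w.o.p.\ the following holds for all $j$ and all dyadic $\eta\in[1/(2W),1]$ with $\nu\geq A$:
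\[
P_j\asymp Q_j\asymp m,\qquad|O_j|\leq m/\varphi,\qquad|X_{jj}|\leq\varphi/\sqrt W\leq(\eta+m)/\varphi.
\]
The last inequality uses $\eta+m\geq2\sqrt{\nu/W}$. Consequently
\begin{equation}\label{eq:Gjj}
\mathsf G^c_{jj}\asymp\frac{\eta(\eta+m)}{(\eta+m)^2+r_k}\quad(j\neq y),\qquad\mathsf G^c_{yy}\asymp\frac\eta{\eta+m}.
\end{equation}

At $\eta=1$, all of $P_j,Q_j,O_j$ are bounded w.o.p., so \eqref{eq:schur} gives $\nu\geq cW>4A$. Halve $\eta$ repeatedly until either $\nu\leq4A$ or $\eta\leq1/W$. By (iii), we still have $\nu\geq A$ when we stop.

If $\eta\leq1/W$, then \eqref{eq:Gjj} gives $\mathsf G^c_{jj}\leq C\eta/m\leq C/W$ for all $j$ in block $k$, and (iv) finishes the proof.

Suppose that $\nu\leq4A$. The entries $\mathsf G^c_{jj}$ with $j\neq y$ are comparable to each other and sum to at most $\nu$. So each is at most $C\nu/W\leq CA/W$. It remains to treat $j=y$ when $k=k_0$. If $r_k\leq(\eta+m)^2$, then $\mathsf G^c_{yy}$ is comparable to the other entries. If not, then $\eta(\eta+m)/r_k\leq C\nu/W=C\eta m$, so $r_k\geq c$. In that case the hypothesis $t_y\leq\varphi^3$ bounds $\psi_y$. This proves \eqref{eq:inblock} with $a=2C_1+5$.
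\end{proof}

\subsection{The density of the kernel vector}

Describe $\psi$, up to a scalar, by the variables
\[
\hp_k=\psi_k/\sqrt{q_k},\qquad g_k=\log(q_{k+1}/q_k)\quad(1\leq k<n).
\]
Terms involving blocks $0$ or $n+1$ are omitted throughout. Put
\[
x_k=\frac{v_k}{q_k}=s_{kk}+s_{k,k+1}e^{g_k}+s_{k,k-1}e^{-g_{k-1}},\qquad
\cH(g)=\sum_k\Big[\log x_k+r_k\Big(\frac1{x_k}-1\Big)\Big].
\]
By \eqref{eq:balance}, $\sum_{k,l}(1-r_k)s_{kl}\log(q_l/q_k)=0$. Since $1/x-1\geq-\log x$, it follows that
\begin{equation}\label{eq:coercive}
\cH(g)\geq\sum_k(1-r_k)\Big[\log x_k-\sum_ls_{kl}\log\frac{q_l}{q_k}\Big]\geq c\sum_k\min(g_k^2,|g_k|).
\end{equation}
The second inequality is the strict form of Jensen's inequality for a variable that takes the values $0,g_k,-g_{k-1}$ with probabilities at least $\eps^2$.

Next we choose coordinates on $\C^{nW}/\C\psi$. Write a vector as $w_k=w_k^\perp+\beta_k\psi_k$ with $w_k^\perp\perp\hp_k$, and set
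\[
\mathsf d_k=(\beta_{k+1}-\beta_k)\sqrt{q_k+q_{k+1}}.
\]
The coordinates $(w^\perp,\mathsf d)$ range over a space of dimension $nW-1$ that depends only on $\hp$. Let $Y_i=X_i-z_ke_i^T$ be a row in block $k$. If $Y_i\psi=0$, then $Y_iw=R_i(w^\perp,\mathsf d)$, where
\begin{equation}\label{eq:row}
R_i(w^\perp,\mathsf d)=Y_iw^\perp+\frac{X_i\hp_{k+1}}{\sqrt{1+e^{-g_k}}}\,\mathsf d_k-\frac{X_i\hp_{k-1}}{\sqrt{1+e^{g_{k-1}}}}\,\mathsf d_{k-1}.
\end{equation}
This row involves only $w^\perp_{k-1},w^\perp_k,w^\perp_{k+1},\mathsf d_{k-1},\mathsf d_k$. Let $\Pi_k$ be the projection onto these coordinates. Define
\[
\Sigma_i=\frac{\pi v_k}We^{t_i}\,\E\big[R_i^*R_i\,\delta(Y_i\psi)\big],\qquad\mathcal J(g)=\frac{v_{k_0}}{Wq_n}\prod_{k<n}(1+e^{g_k}).
\]

\begin{lemma}\label{lem:KR}
Let $d\hp$ be the product of the uniform probability measures on the $n$ unit spheres. After multiplication by an independent uniform phase, $\psi$ has the density
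\begin{equation}\label{eq:density}
\rho=\Big(\frac{W^W}{(W-1)!}\Big)^n\mathcal J(g)\,e^{t_y-W\sum_kr_k}\,e^{-W\cH(g)}\,D(\Sigma_i:i\neq y)
\end{equation}
with respect to $dg\,d\hp$.
\end{lemma}

\begin{proof}
Work in an affine chart $e^*\psi=1$, with $e$ a unit vector. The Kac--Rice formula for the zero of $\psi\mapsto Y\psi$ gives the density
\[
\E\Big[\big|\det(Y|_{e^\perp})\big|^2\prod_{i\neq y}\delta(Y_i\psi)\Big].
\]
This is the coarea formula on the manifold $\{(Y,\psi):Y\psi=0\}$, whose projection to $Y$ is almost everywhere bijective; compare \cite[Chapter 6]{AW}.

When $Y\psi=0$, the ratio $|\det(Y|_{e^\perp})|^2/|e^*\psi|^2$ does not depend on $e$. We evaluate it at $e=\hp_n$, which means $\beta_n=0$. The passage from the orthonormal coordinates $\beta_k\sqrt{q_k}$ to the $\mathsf d_k$ is triangular. So the ratio equals $q_n^{-1}\prod(1+e^{g_k})\,|\det R|^2$. On homogeneous integrands, Lebesgue measure in the chart becomes
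\[
\frac1\pi\prod_k\frac{\pi^Wq_k^W}{(W-1)!}\;dg\,d\hp.
\]
Now apply \eqref{eq:second}, and use that the $t_i$ in block $k$ sum to $Wr_k/x_k$.
\end{proof}

\subsection{Comparison with Gaussian rows}

Let $\Sigma_i^G$ be the value of $\Sigma_i$ for complex Gaussian entries. It is the second moment matrix of $R_i$ conditioned on $Y_i\psi=0$. For $i$ in block $k$, Gaussian conditioning gives
\begin{equation}\label{eq:gauss}
\Sigma_i^G=\mathsf C_k(g)+\mu_i^*\mu_i,\qquad\mu_i(w^\perp,\mathsf d)=-z_kw^\perp_i+z_k\hp_i\,\mathsf a_k(g)\cdot(\mathsf d_{k-1},\mathsf d_k).
\end{equation}
Here $\hp_i$ is the coordinate $i$ of $\hp_k$, and
\[
\mathsf a_k=\frac1{x_k}\Big(-\frac{s_{k,k-1}e^{-g_{k-1}/2}}{\sqrt{1+e^{g_{k-1}}}},\ \frac{s_{k,k+1}e^{g_k/2}}{\sqrt{1+e^{-g_k}}}\Big)
\]
is bounded together with its gradient. The conditional covariance $\mathsf C_k$ is the same for all rows of the block. It is the direct sum of the scalars $s_{kl}/W$ on the spaces $\hp_l^\perp$ and a $2\times2$ matrix on $(\mathsf d_{k-1},\mathsf d_k)$. Only this last part depends on $g$, and its derivatives are $O(1/W)$.

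The random part of \eqref{eq:row} is uncorrelated with $X_i\psi_k$, which carries the fraction $s_{kk}/x_k$ of the variance of $X_i\psi$. So conditioning retains at least this fraction of the variance, and
\begin{equation}\label{eq:Ck}
\mathsf C_k\geq\frac cW\,e^{-C(|g_{k-1}|+|g_k|)}\,\Pi_k,\qquad W\Tr\mathsf C_k\leq W+1,\qquad\sum_{i\text{ in block }k}\|\mu_i\|^2\leq r_k(W+C).
\end{equation}

Let $\mathcal A$ be the set of $\psi$ satisfying \eqref{eq:inblock} with $a+2$ in place of $a$. Call block $k$ \emph{regular} if $\sum_{|l-k|\leq2}|g_l|\leq\log\varphi$.

\begin{lemma}\label{lem:rows}
For every $\psi$ we have $\Tr\Sigma_i\leq Ce^{t_i}$. There is $\alpha=\varphi^C/W$ such that, if $\psi\in\mathcal A$ and $i$ lies in a regular block, then
\begin{equation}\label{eq:defect}
\Sigma_i=(1-\alpha)\Sigma_i^G+\alpha\Sigma_i',\qquad\tfrac12\Sigma_i^G\leq\Sigma_i'\leq\tfrac32\Sigma_i^G,\qquad\pm\partial_{g_l}\Sigma_i'\leq\varphi^C\Sigma_i'.
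\end{equation}
\end{lemma}

\begin{proof}
We have $Y_i\psi=\sqrt{v_k/W}\,(\sum_jb_j\xi_{ij}-\zeta)$. Here $b_j=\sqrt{s_{kl}/v_k}\,\psi_j$ for $j$ in block $l$, and $\zeta=z_k\psi_i\sqrt{W/v_k}$. Thus $b$ is a unit vector and $|\zeta|^2=t_i$. Both $f$ and $|x|^2f(x)$ are bounded probability densities, and $\|R_i\|^2\leq2\|X_i\|^2+2$. So the trace bound follows from \eqref{eq:BC}.

Now let $\psi\in\mathcal A$ and let block $k$ be regular. Then $v_{k\pm1}\leq C\varphi v_k$, so $|b_j|^2\leq\varphi^C/W$ and $t_i\leq\varphi^C$. For a test vector $w=(w^\perp,\mathsf d)$, write $R_iw=\omega_0+\sum\omega_j\xi_{ij}$ with $\omega_0=-z_kw_i^\perp$. Both $\|\omega\|^2$ and $\|\partial_{g_l}\omega\|^2$ are at most $\|\Pi_kw\|^2/W$. Also $|\hp_i|^2\leq\varphi^C/W$, so \eqref{eq:gauss} gives
\[
|\omega_0|^2\leq2|\mu_iw|^2+\varphi^C\|\Pi_kw\|^2/W.
\]
By \eqref{eq:Ck}, all three quantities are at most $\varphi^Cw^*\Sigma_i^Gw$. Lemma \ref{lem:LCLT} now shows that $\Sigma_i-\Sigma_i^G$ and its $g$-derivatives lie between $-\frac\alpha2\Sigma_i^G$ and $\frac\alpha2\Sigma_i^G$, for a suitable $\alpha=\varphi^C/W$. Set $\Sigma_i'=\Sigma_i^G+\alpha^{-1}(\Sigma_i-\Sigma_i^G)$. Finally, $\|\partial_{g_l}\mu_i\|^2\leq\varphi^C/W$, so \eqref{eq:Ck} and Cauchy--Schwarz give $\pm\partial_{g_l}\Sigma_i^G\leq\varphi^C\Sigma_i^G$.
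\end{proof}

Let $\cR$ be a set of rows of $Y$, each carrying a matrix $\Theta_i\geq0$. Let $T_k$ be the set of the remaining rows of $Y$ in block $k$, and put $m_k=|T_k|$. For $\sigma\in\R_+^n$ set
\[
H_k=W\sigma_k\mathsf C_k+\sum_{i\in T_k}\mu_i^*\mu_i.
\]
Let $\cD(\cR,\sigma)$ be the coefficient defined before Lemma \ref{lem:mixed}, with arguments $H_k$ of multiplicity $m_k$ and $\Theta_i$ of multiplicity one. By Lemma \ref{lem:mixed}(c),
\begin{equation}\label{eq:mixture}
D\big((\Sigma_i^G)_{i\notin\cR},(\Theta_i)_{i\in\cR}\big)=\int_{\R_+^n}\cD(\cR,\sigma)\prod_kWe^{-W\sigma_k}\,d\sigma.
\end{equation}

\begin{lemma}\label{lem:upper}
The integral \eqref{eq:mixture} is at most
\[
(CW)^n\,e^{W\sum_k(r_k-1)}\prod_{i\in\cR}C\Tr\Theta_i.
\]
If it is restricted to $\sigma_k\leq\eps/2$ for a given $k$, the bound improves by a factor $e^{-cW}$.
\end{lemma}

\begin{proof}
By \eqref{eq:Ck}, $\Tr H_k\leq(W+C)(\sigma_k+r_k)$. Also $((W+C)/m_k)^{m_k}\leq Ce^{W-m_k}$. By Lemma \ref{lem:mixed}(a) it remains to bound one-dimensional integrals. For $m\leq W$,
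\[
\int_0^\infty We^{-W\sigma}(\sigma+r)^m\,d\sigma\leq e^{Wr}m!\,W^{-m}\leq CWe^{W(r-1)}e^{W-m}.
\]
If $\sigma\leq\eps/2$, then $\sigma+r\leq1-\eps/2$, so $\log(\sigma+r)\leq\sigma+r-1-c$. In that range the integrand is at most $We^{W(r-1)}e^{2(W-m)}e^{-cW}$. Finally, $\sum_k(W-m_k)=|\cR|+1$.
\end{proof}

\subsection{Proof of the flatness bound}

It remains to prove \eqref{eq:flat} on the event \eqref{eq:inblock}. We use that $W^W/(W-1)!\leq We^W$, that $\mathcal J\leq e^{Cn+C\cH}$, and that $t_y\leq\varphi^C$ on $\mathcal A$.

\smallskip\noindent\emph{Step 1: a global bound.} Let $\psi\in\mathcal A$. In regular blocks use $\Sigma_i\leq(1+\alpha)\Sigma_i^G$, at a total cost $e^{\alpha nW}\leq e^{\varphi^Cn}$. Put all rows of the irregular blocks into $\cR$, with $\Theta_i=\Sigma_i$. The $t_i$ in one block sum to at most $CW$, so by Lemma \ref{lem:rows} each irregular block costs $e^{CW}$. By \eqref{eq:coercive} there are at most $C\cH/\log\varphi$ such blocks. Inserting Lemma \ref{lem:upper} into \eqref{eq:density}, the factors $e^{nW}$ and $e^{-W\sum r_k}$ cancel. For large $N$ we obtain
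\[
\rho\leq\exp\big(\varphi^Cn-W\cH(g)/2\big)\qquad\text{on }\mathcal A.
\]
We have $\int e^{-W\cH/4}dg\leq C^n$. So w.o.p., on the event \eqref{eq:inblock}, $W\cH\leq\varphi^Cn$. If $C_0$ is large, \eqref{eq:coercive} then gives
\begin{equation}\label{eq:energy}
\sum_kg_k^2\leq\varphi^Cn/W,\qquad\max_k|g_k|\leq1/\varphi.
\end{equation}
In particular $\psi$ lies in the product set
\[
\mathcal B=\big\{\|\hp_k\|_\infty^2\leq\varphi^{a+1}/W\text{ and }|g_k|\leq1\text{ for all }k\big\}.
\]

\smallskip\noindent\emph{Step 2: the mixture.} We have $\mathcal B\subset\mathcal A$, and on $\mathcal B$ all blocks are regular. Expand $D$ by multilinearity using \eqref{eq:defect}, and apply \eqref{eq:mixture} with $\Theta_i=\Sigma_i'$. On $\mathcal B$ this writes $\rho$ as the marginal of a nonnegative density $\tilde\rho(\hp,g,\cR,\sigma)$. It is obtained by replacing $D$ in \eqref{eq:density} with
\[
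\alpha^{|\cR|}(1-\alpha)^{nW-1-|\cR|}\,\cD(\cR,\sigma)\prod_kWe^{-W\sigma_k}.
\]
The total mass of $\tilde\rho$ is at most one.

We have $\Tr\Sigma_i'\leq C$. By Lemma \ref{lem:upper}, a given set $\cR$ has mass at most $e^{\varphi^Cn}(C\alpha)^{|\cR|}$. There is an extra factor $e^{-cW}$ if a given $\sigma_k$ is at most $\eps/2$. Moreover
\[
\sum_\cR(C\alpha)^{|\cR|}e^{|\cR|}\leq e^{C\alpha nW}\leq e^{\varphi^Cn}.
\]
Since $n\leq W\varphi^{-C_0}$, we may discard a set of mass at most $e^{-\varphi^2}$ and assume that
\begin{equation}\label{eq:typical}
|\cR|\leq\varphi^Cn,\qquad\min_k\sigma_k\geq\eps/2.
\end{equation}

\smallskip\noindent\emph{Step 3: the gradient bound.} Fix $\hp,\cR,\sigma$ satisfying \eqref{eq:typical}, with $\hp$ as in $\mathcal B$, and let $g$ range over $[-1,1]^{n-1}$. Then $H_k\geq c\Pi_k$ by \eqref{eq:Ck}.

Let $\mathsf M$ be the matrix with rows $\mu_i$, $i\in T_k$. By \eqref{eq:gauss}, $\partial_{g_l}\mathsf M$ has rank at most one and norm at most $C$. The matrix $\partial_{g_l}\mathsf C_k$ has rank at most two. Hence $\partial_{g_l}H_k$ has rank at most four, and $\pm\partial_{g_l}H_k\leq CH_k$ by Cauchy--Schwarz. By Lemma \ref{lem:mixed}(b), all the rows in $T_k$ together contribute only $O(1)$ to $\partial_{g_l}\log\cD$. By the same lemma and \eqref{eq:defect}, each row of $\cR$ contributes at most $\varphi^C$. Only the rows in blocks $l$ and $l+1$ depend on $g_l$.

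The derivatives of $\log\mathcal J$ are bounded, and those of $t_y$ are at most $\varphi^C$. So, as a function of $g$, either $\tilde\rho$ vanishes identically or
\begin{equation}\label{eq:gradient}
\tilde\rho=e^{-W\cH(g)+\Phi(g)},\qquad\sum_l|\partial_{g_l}\Phi|\leq\varphi^Cn.
\end{equation}

\smallskip\noindent\emph{Step 4: a shift.} By \eqref{eq:coercive}, $\cH$ has its minimum at $0$, and its Hessian $\mathsf Q$ there is tridiagonal with $c\leq\mathsf Q\leq C$. Fix $k<l$, and let $u=\mathsf Q^{-1}\mathbf 1_{[k,l)}$. Then $\|u\|_\infty\leq C$ by the exponential decay of $\mathsf Q^{-1}$, and
\[
\langle\mathsf Qg,u\rangle=\log(q_l/q_k).
\]
Consider the set where \eqref{eq:energy} and \eqref{eq:typical} hold and $\log(q_l/q_k)>1/\varphi$. Replace $g$ by $g-\tau u$, where $\tau=c_1/(\varphi n)$ and $c_1$ is a small constant. This preserves Lebesgue measure and keeps us inside $\mathcal B$. We have $\|\nabla\cH(g)-\mathsf Qg\|_1\leq C\sum g_k^2$. By \eqref{eq:energy} and \eqref{eq:gradient},
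\[
\log\frac{\tilde\rho(g-\tau u)}{\tilde\rho(g)}\geq\tau\Big(\frac W\varphi-CW\tau n-\varphi^Cn\Big)\geq\frac{c_1W}{2\varphi^2n}\geq\varphi^2,
\]
provided that $C_0$ is large. The image has mass at most one, so the set has mass at most $e^{-\varphi^2}$. The opposite sign is treated in the same way. A union bound over $k,l$ completes the proof of Proposition \ref{prop:flat}.\qed

\section{Decay of the product of the two corner blocks}\label{sec:product}

An \emph{interval} is a set $J$ of consecutive blocks. In the periodic model we require $|J|<L$. Let $X^J$ be the corresponding principal submatrix, which is block tridiagonal, and let $G^J=(X^J-z)^{-1}$.

\begin{proposition}\label{prop:product}
Let $J=[1,n]$ be an interval, let $|z|\leq1$, and write $G=G^J$. Then, for every $W\geq1$,
\[
\E\big(\|G_{1n}\|\,\|G_{n1}\|\big)^{1/4}\leq CW^Ce^{-cn/W}.
\]
\end{proposition}

Steps 2 and 3 below adapt the proof of Drogin \cite{Dro}. The conditioning on Schur complements goes back to \cite{Sch}. The rank-one dilation, and the two alternative bounds on its cost, are taken from \cite{Dro}. Here we also condition on the lower blocks, which freezes $G_{n1}$.

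\begin{proof}
\emph{Step 1: an a priori bound.} Let $i',j'$ be coordinates in block $1$, and let $i,j$ be coordinates in block $n$. Then $G_{i'i}G_{jj'}=-\partial G_{i'j'}/\partial X_{ij}$. As a function of $X_{ij}$, the entry $G_{i'j'}$ is a ratio of two affine functions. So its logarithmic derivative is bounded by a sum of two terms $|X_{ij}-\zeta|^{-1}$, with $\zeta$ independent of $X_{ij}$. Each term has expectation at most $C\sqrt W$. Since $\E\|G_{11}\|\leq CW^2$, Cauchy--Schwarz and summation over the coordinates give
\begin{equation}\label{eq:wegner}
\E\big(\|G_{1n}\|\,\|G_{n1}\|\big)^{1/2}\leq CW^C.
\end{equation}

\smallskip\noindent\emph{Step 2: conditional independence.} Write $B_k=X_{k,k+1}$, and set
\[
\Gamma_1=X_{11}-z,\qquad\Gamma_{k+1}=X_{k+1,k+1}-z-X_{k+1,k}\Gamma_k^{-1}B_k.
\]
Let $e$ be a coordinate vector in block $n$, and let $\psi=Ge$ and $\hp_k=\psi_k/\|\psi_k\|$. Then
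\[
\psi_n=\Gamma_n^{-1}e,\qquad\psi_k=-\Gamma_k^{-1}B_k\psi_{k+1},\qquad G_{n1}=\pm\Gamma_n^{-1}X_{n,n-1}\Gamma_{n-1}^{-1}\cdots X_{21}\Gamma_1^{-1}.
\]
Replacing the diagonal blocks by the $\Gamma_k$ is a change of variables with Jacobian one. So, given all $\Gamma_k$ and all $X_{k+1,k}$, the $B_k$ are independent. The conditional density of $B_k$ is proportional to its original density times the density of $X_{k+1,k+1}$ evaluated at $\Gamma_{k+1}+z+X_{k+1,k}\Gamma_k^{-1}B_k$.

For $k=n-1,\dots,1$ in turn, write
\[
B_k=B_k^\perp+\varrho_k\mathsf u_k\hp_{k+1}^*,\qquad B_k^\perp\hp_{k+1}=0,\quad\|\mathsf u_k\|=1,\quad\varrho_k>0.
\]
The direction $\hp_k$ is determined by $\Gamma_k$ and $\mathsf u_k$. Let $\mathcal F$ be generated by all $\Gamma_k$, $X_{k+1,k}$, $B_k^\perp$ and $\mathsf u_k$. Given $\mathcal F$, the $\varrho_k$ are independent, with densities proportional to $\varrho^{2W-1}e^{-U_k(\varrho)}$. The Hessian bound on $\log f$ gives
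\[
|U_k''|\leq CW\big(1+\|X_{k+1,k}\Gamma_k^{-1}\mathsf u_k\|^2\big).
\]
Moreover, $Z:=\|\psi_1\|\|G_{n1}\|$ is an $\mathcal F$-measurable multiple of $\prod_k\varrho_k$.

Call $k$ \emph{good} if
\[
\varrho_k^2\big(1+\|X_{k+1,k}\Gamma_k^{-1}\mathsf u_k\|^2\big)=\|B_k\hp_{k+1}\|^2+\frac{\|X_{k+1,k}\psi_k\|^2}{\|\psi_{k+1}\|^2}\leq C_2,
\]
where $C_2$ is a large constant. Let $\pi_k=\Pp(k\text{ is good}\mid\mathcal F)$ and $\tau=1/(2\sqrt W)$. Let $p$ be the conditional density of $\varrho_k$. At every good value $\varrho$,
\[
(1+\tau)p((1+\tau)\varrho)\cdot(1-\tau)p((1-\tau)\varrho)\geq c\,p(\varrho)^2.
\]
Consider a window $|\log\varrho-h|\leq\tau/4$, and let $E$ be the set of good values in it. The sets $(1\pm\tau)E$ lie outside the window, and their probabilities add up to at least $c\Pp(E\mid\mathcal F)$. Hence, for every $h$,
\[
\Pp\big(|\log\varrho_k-h|>\tau/4\mid\mathcal F\big)\geq c\pi_k.
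\]
Let $\chi_k=\varrho_k^{1/4}/\E[\varrho_k^{1/2}\mid\mathcal F]^{1/2}$. Then
\[
2-2\E[\chi_k\mid\mathcal F]=\E[(\chi_k-1)^2\mid\mathcal F]\geq c\pi_k/W.
\]
By conditional independence, $\E[Z^{1/4}\mid\mathcal F]\leq\E[Z^{1/2}\mid\mathcal F]^{1/2}e^{-c\sum\pi_k/W}$. Cauchy--Schwarz, Jensen's inequality and \eqref{eq:wegner} now give
\begin{equation}\label{eq:good}
\E Z^{1/4}\leq CW^C\Big(\E\,e^{-c\,\#\{\text{good }k\}/W}\Big)^{1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: many indices are good.} Suppose that $k+2<n$ and that all blocks in the block rows $k,k+1,k+2$ have norm at most a large constant. This has probability at least $1/2$. If $\|\psi_{k+2}\|\leq\|\psi_{k+1}\|$, then the equation
\[
X_{k+1,k}\psi_k=-(X_{k+1,k+1}-z)\psi_{k+1}-B_{k+1}\psi_{k+2}
\]
shows that $k$ is good. Otherwise $\|\psi_{k+1}\|\leq\|\psi_{k+2}\|$, and $k+1$ is good by definition. Disjoint triples of block rows are independent. So the expectation in \eqref{eq:good} is at most $Ce^{-cn/W}$. Summing over the $W$ choices of $e$ completes the proof.
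\end{proof}

\section{Resolvent decay, localization and delocalization}\label{sec:main}

Fix $z\in\mathbb D_\eps$. For an interval $J=[p,q]$ put
\[
\Xi(J)=\log\|G^J_{pq}\|,\qquad\Xi'(J)=\log\|G^J_{qp}\|.
\]
These two variables have the same law, because $X^T$ has the law of $X$. There are at most $N^2$ intervals, so bounds that hold w.o.p.\ for each of them hold w.o.p.\ for all of them.

\begin{proposition}\label{prop:interval}
With overwhelming probability, for every interval $J=[p,q]$ and every $k\in J$,
\[
\|G^J_{kp}\|\leq e^{\varphi^C-c|k-p|/W},\qquad\|G^J_{kq}\|\leq e^{\varphi^C-c|k-q|/W}.
\]
\end{proposition}

\begin{proof}
Let $J$ be the union of $J_1=[p,k]$ and $J_2=[k+1,q]$, and let $B=X_{k,k+1}$. Two applications of the resolvent identity give
\[
G^J_{pq}=-G^{J_1}_{pk}\big(B-BG^J_{k+1,k}B\big)G^{J_2}_{k+1,q}.
\]
So, by the bounds on \eqref{eq:local}, w.o.p.
\begin{equation}\label{eq:glue}
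\Xi(J)\leq\Xi(J_1)+\Xi(J_2)+C\varphi^2.
\end{equation}

\smallskip\noindent\emph{Step 1: short intervals.} We claim that w.o.p.
\begin{equation}\label{eq:short}
\Xi(J)\leq C\varphi^2\qquad\text{if }|J|\leq\max(1,W\varphi^{-C_0}).
\end{equation}
For a single block this is the bound on \eqref{eq:local}. Otherwise we turn $X^J-z$ into a balanced chain by rescaling three blocks and changing the last shift. Set
\[
\tilde s_{pp}=1-s_{p,p+1},\qquad\tilde s_{q,q-1}=(1-|z|^2)s_{q-1,q},\qquad\tilde s_{qq}=1-\tilde s_{q,q-1},
\]
and let $z_k=z$ for $k<q$ and $z_q=0$. Then \eqref{eq:balance} holds. Denote the rescaled matrix by $\tilde X$ and the inverse of the chain by $\tilde G$.

For $y$ in block $q$, the column $\tilde Ge_y$ spans the kernel of the chain with row $y$ deleted. Here $t_y=0$, because $z_q=0$. Proposition \ref{prop:flat} gives $\|\tilde G_{pq}e_y\|\leq2\|\tilde G_{qq}e_y\|$ for all such $y$. Hence $\|\tilde G_{pq}\|\leq2\sqrt W\|\tilde G_{qq}\|$.

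Let $J'=[p,q-1]$ and $B=X_{q-1,q}$, and let $\tilde G^{J'}$ be the inverse of the chain restricted to $J'$. Then
\begin{gather*}
\tilde G^{J'}_{p,q-1}=-\tilde G_{pq}\tilde G_{qq}^{-1}B^{-1},\qquad
\tilde G_{qq}^{-1}=\tilde X_{qq}-\tilde X_{q,q-1}\tilde G^{J'}_{q-1,q-1}B,\\
G^{J'}_{p,q-1}=\big(I+G^{J'}_{pp}(\tilde X_{pp}-X_{pp})\big)\tilde G^{J'}_{p,q-1}.
\end{gather*}
All factors other than the corner blocks are of the type \eqref{eq:local}. So $\Xi(J')\leq C\varphi^2$, and \eqref{eq:glue} gives \eqref{eq:short}.

\smallskip\noindent\emph{Step 2: intervals of length $W\varphi^3$.} Let $n_1=\lceil W\varphi^3\rceil$. An interval of length at most $2n_1$ is a union of at most $C\varphi^{C_0+3}$ short intervals. By \eqref{eq:glue} and \eqref{eq:short}, there is $\Lambda=\varphi^C\geq\varphi^3$ such that w.o.p.
\begin{equation}\label{eq:medium}
\Xi(J),\ \Xi'(J)\leq\Lambda\qquad\text{if }|J|\leq2n_1.
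\end{equation}
If also $|J|\geq n_1$, then Proposition \ref{prop:product} and Markov's inequality give $\Xi(J)+\Xi'(J)\leq-c\varphi^3$ w.o.p.

Let $\bar\Xi$ and $\bar\Xi'$ be the two variables clipped to $[-2\Lambda,\Lambda]$. If one of them is clipped from below, their sum is at most $-\Lambda$. So in all cases $\bar\Xi+\bar\Xi'\leq-c\varphi^3$ w.o.p. The two variables have the same law, and therefore
\[
\E\,\bar\Xi(J)\leq-c\varphi^3\qquad\text{if }n_1\leq|J|\leq2n_1.
\]

\smallskip\noindent\emph{Step 3: long intervals.} Divide an interval $J$ with $|J|\geq n_1$ into $M$ intervals $J_i$ with lengths in $[n_1,2n_1]$. The variables $\bar\Xi(J_i)$ are independent. By \eqref{eq:glue}, \eqref{eq:medium} and Hoeffding's inequality, w.o.p.
\[
\Xi(J)\leq-cM\varphi^3+CM\varphi^2+C\Lambda\varphi\sqrt M\leq C\Lambda^2-c'|J|/W.
\]
By \eqref{eq:medium}, a bound of this form also holds for $|J|<n_1$. The same is true for $\Xi'$. Finally, for $k>p$,
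\[
G^J_{kp}=-G^J_{kk}X_{k,k-1}G^{[p,k-1]}_{k-1,p},
\]
and there is a symmetric formula for $G^J_{kq}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:res}]
Let $G=(X-z)^{-1}$. Removing block $l$ leaves at most two intervals. If $k$ lies in such an interval $J$, then
\[
G_{kl}=-\sum_{p\in J:\ d(p,l)=1}G^J_{kp}X_{pl}G_{ll}.
\]
Every $p$ in this sum is an endpoint of $J$. Proposition \ref{prop:interval} and the bounds on \eqref{eq:local} give the decay estimate. Summing over the blocks gives $\|G\|\leq\exp(\varphi^C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loc}]
Let $\mathcal E_y(z)$ be the event that, for some interval $J$ avoiding the block of $y$, the matrix $X^J-z$ is singular or a bound of Proposition \ref{prop:interval} fails. This event does not involve $X_{yy}$. By Lemma \ref{lem:average}, w.o.p.\ every eigenvalue $\lambda\in\mathbb D_\eps$ has a coordinate $y$ such that $\mathcal E_y(\lambda)$ does not occur. Let $k_*$ be the block of $y$. On each interval $J$ left after removing $k_*$, the eigenvalue equation gives
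\[
\psi_k=-\sum_{p\in J:\ d(p,k_*)=1}G^J_{kp}(\lambda)X_{pk_*}\psi_{k_*}.
\]
Since $\|\psi_{k_*}\|\leq1$, and w.o.p.\ all blocks of $X$ have norm at most $e^{\varphi^2}$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deloc}]
The hypothesis says that $L\leq W\varphi^{-C_0}$. For $z\in\mathbb D_\eps$, the matrix $X-z$ is a balanced chain. Let $\mathcal E_y(z)$ be the event that one of the following three statements fails.
\begin{enumerate}
\item[(i)] After deleting row $y$, the kernel of $X-z$ is spanned by a single vector $\psi$.
\item[(ii)] If $t_y\leq\varphi^3$, then $\psi$ satisfies \eqref{eq:inblock} and \eqref{eq:flat}.
\item[(iii)] $|\sum_{j\neq y}X_{yj}\psi_j|\leq\varphi\sqrt{v_{k_0}/W}$, where $k_0$ is the block of $y$.
\end{enumerate}
This event does not involve $X_{yy}$. Its complement has overwhelming probability, by Proposition \ref{prop:flat} and because row $y$ is independent of $\psi$. Also $\max_y|X_{yy}|\leq\varphi/\sqrt W$ w.o.p.

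By Lemma \ref{lem:average}, w.o.p.\ every eigenvalue $\lambda\in\mathbb D_\eps$ has a $y$ for which (i)--(iii) hold at $z=\lambda$. By (i), its eigenvector is $\psi$. Row $y$ of the eigenvalue equation and (iii) give $|\lambda\psi_y|\leq C\varphi\sqrt{v_{k_0}/W}$, so $t_y\leq C\varphi^2\leq\varphi^3$. Hence \eqref{eq:inblock} and \eqref{eq:flat} hold. For a unit vector, \eqref{eq:flat} gives $|\log(Lq_k)|\leq1/\varphi$ for every $k$. Then $v_k\leq2/L$, and \eqref{eq:inblock} gives $\|\psi\|_\infty^2\leq2\varphi^a/N$.
\end{proof}

\end{document}
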